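# A fibration theorem for zero-cycles with arbitrary degenerate fibres

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $k$ be a number field. A *variety* is smooth, quasi-projective and geometrically integral, and $X_v=X\otimes_k k_v$. A *Hilbert subset* is the set of closed points of a dense open set over which a given connected finite étale cover has connected fibre.

For $X$ projective, let $CH_v(X)$ be $CH_0(X_v)$, taken modulo norms from $\bar k_v$ if $v$ is archimedean. Put $\widehat{CH}_{\mathbf A}(X)=\prod_v\varprojlim_m CH_v(X)/m$. The conjectures of Colliot-Thélène, Sansuc, Kato and Saito predict the following properties, each of which implies the next.

- **(E)** Every $z\in\widehat{CH}_{\mathbf A}(X)$ orthogonal to $\mathrm{Br}\,X$ comes from $\varprojlim CH_0(X)/m$.
- **(E′)** For every such $z$ and every $m$, some zero-cycle on $X$ equals $z_v$ in $CH_v(X)/m$ at all places $v$.
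- **(E₁)** If a family of local zero-cycles of degree 1 is orthogonal to $\mathrm{Br}\,X$, then $X$ has a zero-cycle of degree 1.

Throughout, $f:X\to C$ is a morphism from a projective variety onto a projective curve, with geometrically integral generic fibre $X_\eta$. We assume that Ш(Jac $C$) is finite, so that $C$ satisfies (E) by Saito [Sa]; see [W, §1.1].

### Previous results

Liang [L] proved (E₁) and a cohomological weak approximation for $X$. He assumes that all fibres are geometrically integral and that those over a Hilbert subset satisfy the Hasse principle, respectively weak approximation. Wittenberg [W] allowed fibres split by abelian extensions.

The strongest general result I know is due to Harpaz and Wittenberg [HW1]. Property (E) passes from the fibres over a Hilbert subset to $X$, provided that $X_{\bar\eta}$ has trivial abelian fundamental group and has $CH_0=\mathbb Z$ over all algebraically closed fields. Their underlying existence theorem excludes multiple fibres, and it controls only Brauer classes that come from $X_\eta$.

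Ieronymou [I1, I2] treated K3 surfaces and, under Tate or Mumford–Tate hypotheses, certain smooth fibrations over $\mathbb P^1$. He requires torsion-free geometric Picard groups. For Enriques and bielliptic surfaces, [BB, B+] give conditional results for obstructions that are a priori finer than the Brauer–Manin obstruction.

### New results

Nothing is assumed below about the singular fibres. In particular, they may be multiple.

**Theorem A.** Let $z\in\widehat{CH}_{\mathbf A}(X)$ be orthogonal to $\mathrm{Br}\,X$. Let $H\subset C$ be a Hilbert subset, $S$ a finite set of places, and $\psi:\prod_{v\in S}CH_v(X)\to A$ a homomorphism to a finite abelian group.

1. For every $n\ge1$ there are $\theta\in H$, with $X_\theta$ smooth, and an adelic point $x$ of $X_\theta$ over $k(\theta)$, such that $x$ is orthogonal to all of $\mathrm{Br}(X_\theta)[n]$ and $\psi(x)=\psi(z)$.
2. If $H^1(X_\eta,\mathcal O)=0$, there are such a $\theta$ and a family $x$ of local zero-cycles of degree 1 on $X_\theta$, such that $x$ is orthogonal to all of $\mathrm{Br}\,X_\theta$ and $\psi(x)=\psi(z)$.

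Here $\psi(x)$ is computed by pushing forward to $X$.

**Theorem B.** Let $H\subset C$ be a Hilbert subset over which $f$ is smooth.

1. If $H^1(X_\eta,\mathcal O)=0$ and the fibres over $H$ satisfy (E₁), respectively (E′), then so does $X$.
2. If $CH_0(X_\eta\otimes\overline{k(X)})\otimes\mathbb Q=\mathbb Q$ and the fibres over $H$ satisfy (E′), then $X$ satisfies (E).
3. Let $X_\eta$ be arbitrary and fix $n$. Suppose that whenever $\theta\in H$ and $X_\theta$ has an adelic point $x$ orthogonal to $\mathrm{Br}(X_\theta)[n]$, it has a zero-cycle of degree 1. Then $X$ satisfies (E₁). If every such $x$ agrees with a global zero-cycle modulo any given integer at any given finite set of places, then $X$ satisfies (E′).

Part 1 replaces all the geometric hypotheses of [HW1] by $H^1(X_\eta,\mathcal O)=0$, for the properties (E₁) and (E′). Part 2 removes their hypothesis on the fundamental group for (E) itself. The case $n=1$ of Theorem A already extends Liang's theorem to arbitrary degenerations (see the remark in §6). For irregular fibres I do not remove the bound $n$.

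**Corollary C.** Let $\mu_r$ act faithfully on a projective variety $X'$ with $H^1(X',\mathcal O)=0$. If all twists of $X'$ by $\mu_r$-torsors over finite extensions of $k$ satisfy (E₁), respectively (E′), then so does every smooth projective model of $X'/\mu_r$.

In particular, (E₁) for K3 surfaces implies (E₁) for Enriques surfaces, and likewise for (E). By [I1], Skorobogatov's conjecture on rational points of K3 surfaces therefore implies (E₁) for all Enriques surfaces.

### Method

When $H^1(X_{\bar\eta},\mathbb Q/\mathbb Z)\ne0$, the fibres carry many Brauer classes that do not come from $X_\eta$. We control them through a strong approximation theorem for integral zero-cycles on finite gerbes over curves (Theorem 9).

Several ideas are borrowed. Lemma 3 adapts Moret-Bailly's proof of Rumely's theorem [MB]. Lemma 2 is a form of Harari's formal lemma [H]. The Sylow induction follows [HW2]. The use of finite covers of open subsets to capture Brauer classes is due to Harari and Stix [HS].

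## 2. Local data

Let $Y$ be a variety and $A$ a finite abelian group. A **datum** on $Y$ consists of sets $\Omega_v$ of closed points of $Y_v$ and maps $\psi_v:\Omega_v\to A$ satisfying three conditions.

- For finite $v$, the set $\Omega_v$ is nonempty and open in $Y(\bar k_v)$. For $x'$ sufficiently near $x$ in $Y(\bar k_v)$, we have $\psi_v(x')=[k_v(x'):k_v(x)]\,\psi_v(x)$. The degree makes sense by Krasner's lemma.
- For archimedean $v$, the set $\Omega_v$ consists of all complex points and some components of the real locus. The map $\psi_v$ vanishes on complex points, is constant on real components, and is killed by 2.
- Outside a finite set $T$ of places, $\psi_v=0$ and $\Omega_v$ is the set of integral closed points of a model of $Y$.

A zero-cycle on $Y_v$ is *admissible* if it is supported in $\Omega_v$ up to even multiples of real points. We extend $\psi_v$ linearly, by zero on those multiples. A global cycle $z$ is admissible if all its localisations are, and then $\psi(z)=\sum_v\psi_v(z)$.

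The word *close*, for effective cycles of equal degree $d$, refers to the topology of $\mathrm{Sym}^dY(k_v)$. A cycle close to a closed point is a closed point with the same residue field. For finite $v$, admissibility is an open condition in this topology and $\psi_v$ is locally constant.

We use two standard facts about a finite extension $F/k_v$, for $v$ finite. If $h$ is smooth and $x$ is an $F$-point, every $\bar k_v$-point $t$ near $h(x)$ lifts to an $F(t)$-point near $x$. In positive dimension, any $F$-point can be perturbed to have residue field exactly $F$.

**Examples.** Evaluation of a Brauer class satisfies the conditions on $\psi_v$, since the class is constant on a pointed étale neighbourhood of $x$.

For $Y$ projective, so does a homomorphism from $\prod_{v\in S}CH_v(Y)$ to $A$. Indeed, choose $\dim Y$ families of smooth complete intersection curves, each fibring a neighbourhood of $x$, with independent tangents at $x$. A nearby point $x'$ is joined to $x$ by short steps along these curves, all defined over $k_v(x')$. Each step is divisible by $|A|$ over that field, because multiplication by $|A|$ is étale on the relative Jacobians.

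**Property (SA).** Let $\Sigma\subset A$ be the group of values of admissible global cycles. For a character $\lambda:A\to\mathbb Q/\mathbb Z$, say that $\lambda\psi$ is *Brauer* if some $b\in\mathrm{Br}\,Y$ satisfies $\lambda\psi_v(x)=\mathrm{inv}\,b(x)$ for all $v$ and all $x\in\Omega_v$. We may then replace $b$ by its $|A|$-primary part.

Let $\Sigma^{\rm Br}$ be the common kernel of these $\lambda$. Reciprocity gives $\Sigma\subset\Sigma^{\rm Br}$. We say that **$Y$ satisfies (SA)** if $\Sigma=\Sigma^{\rm Br}$ for every datum. Equivalently, every datum with values in some $p^{-i}\mathbb Z/\mathbb Z$ and with $\Sigma=0$ is Brauer.

A datum pulls back along a morphism $h:Y'\to Y$, where $Y'$ may be a variety over a finite extension of $k$. At a large finite set $T$ of places use $h^{-1}\Omega_v$, assumed nonempty, together with all complex points, and the map $\psi_vh_*$. Elsewhere use integral points. Then $\Sigma(Y')\subset\Sigma(Y)$.

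**Lemma 1.** Let $\mathcal Y$ be a smooth model of $Y$ over $\mathcal O_T$ with geometrically integral fibres, and let $m$ be invertible in $\mathcal O_T$. Let $\mathcal N$ be the group of $m$-primary classes in $\mathrm{Br}\,Y$ that vanish at all integral closed points at all $v\notin T$. Then descending chains of subgroups of $\mathcal N$ stabilise.

*Proof.* The residue of $b\in\mathcal N$ along $\mathcal Y_{\mathbb F_v}$ lies in $H^1(\mathcal Y_{\mathbb F_v},\mathbb Q/\mathbb Z)$. Up to sign, its value on the Frobenius of a closed point is the invariant of $b$ at an unramified lift. So it vanishes by Chebotarev's theorem, and $b\in\mathrm{Br}\,\mathcal Y$ by purity. For $p\mid m$, the group $\mathrm{Br}(\mathcal Y)[p]$ is a quotient of the finite group $H^2(\mathcal Y,\mu_p)$. Hence $\mathcal N$ is of cofinite type. ∎

**Lemma 2.** Let $h:Y'\to Y$ be a morphism of $k$-varieties with a section, and let $Y^0\subset Y'$ be dense open. Pull back a datum from $Y$ to $Y^0$. If $T$ is large enough, then $\Sigma^{\rm Br}(Y)\subset\Sigma^{\rm Br}(Y^0)$. In particular, (SA) for $Y^0$ implies (SA) for $Y$.

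*Proof.* Spread everything out over $\mathcal O_{T_0}$, with $|A|$ invertible. Apply Lemma 1 to $Y^0$. We obtain $T\supset T_0$ such that a class in $\mathcal N$ vanishing on $Y^0\cap h^{-1}\Omega_v$ for $v\in T\setminus T_0$ does so for all $v\notin T_0$.

This applies to any $|A|$-primary $b\in\mathrm{Br}\,Y^0$ inducing the pull-back of $\lambda\psi$. By [H, Thm 2.1.1], a class in $\mathrm{Br}\,Y^0\setminus\mathrm{Br}\,Y'$ is nonzero somewhere on $Y^0(k_v)\cap\mathcal Y'(\mathcal O_v)$ for infinitely many $v$. So $b\in\mathrm{Br}\,Y'$. By continuity, its restriction to the section induces $\lambda\psi$. ∎

## 3. Affine curves

In this section $U$ is any affine curve, $\bar U$ its smooth completion, $M=\bar U\setminus U$ the reduced boundary, and $J$ the generalised Jacobian of $(\bar U,M)$.

Write $z\sim z'$ if $z-z'=\mathrm{div}(s)$ with $s|_M=1$. Let $P$ and $P_v$ be the groups of classes over $k$ and $k_v$. They classify line bundles trivialised along $M$, and their degree-zero parts are $J(k)$ and $J(k_v)$. We use three facts.

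**(a)** For large $d$, the map from $\mathrm{Sym}^dU$ to the variety of classes of degree $d$ is an affine-space bundle, by Riemann–Roch. It is therefore open on $k_v$-points. The same holds over $\mathcal O_v$ at places of good reduction.

**(b)** If $W\subset J(\mathbf A_f)$ is an open subgroup, then $J(k)+W$ has finite index. This follows from the compactness of $\prod_v\mathrm{Pic}^0(\bar U_v)$ and the finiteness of the ray class groups of $k(M)$.

**(c)** At a real place, $\sim$ preserves the parity of the degree on each component of $U(\mathbb R)$. Twice any cycle is equivalent to a cycle of complex points: move it over $\mathbb C$ and take the norm. The same holds for the difference of two points in one component, since $J(\mathbb R)^0$ is divisible.

**Lemma 3.** Fix a datum on $U$ and a global cycle $z$. Suppose $z\sim z_v+e_v$ for all $v$, where $z_v$ is admissible, $e_v$ is effective and reduced, and $e_v=0$ for archimedean $v$ and for almost all $v$.

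Then there is a closed point $y\in U$ whose localisations are $y'_v+e'_v$, where $e'_v$ is arbitrarily close to $e_v$, and $y'_v$ is effective and admissible with $\psi_v(y'_v)=\psi_v(z_v)$. We may also require:

- (i) $y$ lies in a given Hilbert subset;
- (ii) $k(y)=k(g(y))$ for a given nonconstant morphism $g$ to a curve;
- (iii) $y$ has a localisation arbitrarily close to each of finitely many given distinct points $t_i\in\Omega_{v_i}$, nonarchimedean or real.

*Proof.* At finite places, (iii) is obtained by transferring $t_i$ from $z_{v_i}$ to $e_{v_i}$. Fix a closed point $a$ of $U$. Enlarge $T$ so that, outside $T$, the pair $(\bar U,M)$ has good reduction, $e_v=0$, and $z$ and $a$ are integral.

*Finite places.* For finite $v\in T$, choose an effective admissible $E_v$ of large degree, disjoint from $e_v$. By (a) there is an open subgroup $W_v\subset J(k_v)$ such that every class in $E_v+W_v$ contains an effective cycle close to $E_v$.

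Replace $a$ by a multiple, and choose effective admissible cycles $a_v$ of degree $\deg a$ whose supports contain that of $z_v-E_v$. By (b), we can multiply $a$ and the $a_v$ by a common positive integer and change $a$ by an element of $J(k)$, so that $a-a_v\in W_v$ for finite $v\in T$ and the class of $a$ remains integral outside $T$.

Let $\nu$ be a large multiple of $2|A|$. Put $D=z+\nu a$ and
$$\mathcal E=\{s:\ \mathrm{div}(s)+D\ge0,\ s|_M=1\}.$$
This affine space parametrises the effective cycles equivalent to $D$. For finite $v\in T$,
$$D\in e_v+(z_v-E_v+\nu a_v)+E_v+W_v .$$
The bracket is effective and admissible. Perturb it off $e_v$, absorbing the error in $W_v$. Thus a nonempty open subset of $\mathcal E(k_v)$ gives cycles of the required form.

The trivialised bundle $\mathcal O(D)$ extends over $\mathcal O_T$. So $\mathcal E$ extends to an affine bundle over $\mathcal O_T$, whose integral points give cycles integral outside $T$.

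For large $\nu$, the incidence variety in $\mathcal E\times U$ is an affine bundle over $U$. It therefore stays irreducible over any irreducible cover of $U$. Also, $g$ is injective on the geometric points of a general member of $\mathcal E$: pairs of distinct points with equal image form a set of dimension at most 1, and each pair imposes two conditions.

So irreducibility of the cycle, (i) and (ii) hold on a Hilbert subset of $\mathcal E(k)$. Membership in it is ensured by congruences at finitely many places outside $T$ [Ek, proof of Thm 1.3]. Altogether, the points of $\mathcal E(k)$ satisfying our conditions at the finite places contain a coset of a full lattice in $\mathcal E(k\otimes\mathbb R)$.

*Real places.* It remains to show that, for real $v$, the acceptable part of $\mathcal E(k_v)$ contains a translate of any compact set. Call a component *forbidden* if it is not in $\Omega_v$. By (c), we may assume that $z_v$ avoids the forbidden components and has odd multiplicity at the real $t_i$.

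Write $z_v=z+\mathrm{div}(h)$ with $h|_M=1$. Choose a divisor $F\ge M$, supported on $M\cup\mathrm{supp}\,z_v$, with $z_v+2F\ge M$. Let $(u_i)$ be a basis of $H^0(\bar U_v,\mathcal O(\frac\nu2a-F))$, which has no base point for large $\nu$. Put $s_1=h\sum u_i^2$. Then
$$\mathrm{div}(s_1)+D=z_v+2F+(\text{an effective divisor without real points}),$$
so $s_1$ is a translation vector of $\mathcal E$.

Let $s$ range over a compact subset of $\mathcal E(k_v)$. On a forbidden component, $s/s_1$ is continuous and tends uniformly to $+\infty$ at any ends. Hence, for large $\lambda$, the cycle of $s+\lambda s_1$ avoids the forbidden components. It has a real point near each $t_i$, where the section $s_1$ changes sign. By (c) its value is $\psi_v(z_v)$. ∎

We use Bertini's theorem in the following form [KA]. On an affine variety $Y$, any $\dim Y-1$ general polynomials of large degree vanishing on a given finite set cut out a smooth geometrically integral curve.

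**Corollary 4.** Given a datum on an affine variety $Y$ of positive dimension, every element of $\Sigma$ is the value of an admissible closed point. Conditions (i)–(iii) may be imposed.

*Proof.* Perturb the $t_i$ to be localisations of global closed points. Take a curve through these points, the support of the given admissible cycle, a point of the Hilbert subset, and two points separated by $g$. By adding finitely many points, make it meet every $\Omega_v$. Apply Lemma 3 on this curve. ∎

For the rest of this section let $J_0=\mathrm{Jac}\,\bar U$ and assume that Ш$(J_0)$ is finite. Recall that $H^2(k,J_0)\cong\bigoplus_{v\text{ real}}H^2(k_v,J_0)$ [Mi, I.6.26] and that $H^3(k,\mathbb G_m)=0$. The next statement is close to the duality theorem of [W, §5].

**Proposition 5.** The curve $U$ satisfies (SA).

*Proof.* Take a datum with values in $\mathbb Q/\mathbb Z$ and $\Sigma=0$. At archimedean places replace $P_v$ by its quotient by norms. Let $G_v\subset P_v$ be the open subgroup of classes of admissible cycles. Let $\mathbf P$ be the restricted product of the $P_v$ with respect to the $G_v$, and put $G=\prod G_v$.

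By Lemma 3, $\psi$ defines a character of $G$ that is trivial on the elements coming from $P$. By (b), $G+P$ has finite index in $\mathbf P$. So $\psi$ extends to a continuous character of $\mathbf P/P$ of finite order.

The idèles of $k(M)$ map to $\mathbf P$ by $s|_M\mapsto\mathrm{div}(s)$. Class field theory turns the restriction of $\psi$ into a class $\chi\in H^1(M,\mathbb Q/\mathbb Z)$. Its corestriction to $k$ is zero, since the idèles of $k$ map to zero.

The obstruction to $\chi$ being the residue of a class in $\mathrm{Br}\,U$ lies in $H^3(\bar U,\mathbb G_m)\subset H^2(k,\mathrm{Pic}\,\bar U_{\bar k})$. Its image in $H^2(k,\mathbb Z)$ is the corestriction of $\chi$, so it lies in $H^2(k,J_0)$. At a real place, $\psi_v$ is induced by a class in $\mathrm{Br}\,U_v=(\mathbb Z/2)^{\pi_0U(\mathbb R)}$ (Witt). By Weil reciprocity that class has residue $\chi_v$. So the obstruction vanishes at the real places, and hence vanishes.

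By Weil reciprocity again, after subtracting a class of $\mathrm{Br}\,U$, our character factors through $\prod_vCH_v(\bar U)$. It is continuous and kills $\mathrm{Pic}\,\bar U$. By (E) for $\bar U$ and Pontryagin duality, it comes from $\mathrm{Br}\,\bar U$. ∎

Write $\mu=\mathbb Q/\mathbb Z(1)$.

**Lemma 6.** If $U(k_v)$ has no compact component for any real $v$, then $H^3(U,\mu)=0$.

*Proof.* Let $\Lambda$ be the lattice of degree-zero divisors supported on $M_{\bar k}$. The quotient of $R\Gamma(U_{\bar k},\mathbb G_m)$ by $\bar k^*$ is the complex $\mathcal M=[\Lambda\to J_0(\bar k)]$ in degrees 0 and 1. So $H^3(U,\mu)=H^3(U,\mathbb G_m)$ embeds in $H^3(k,\mathcal M)$. Consider the exact sequence
$$H^2(k,\Lambda)\to H^2(k,J_0)\to H^3(k,\mathcal M)\to H^3(k,\Lambda).$$
Restriction to the real places is injective on the second term. By Poitou–Tate it is surjective on the first and injective on the fourth. Hence it is injective on the third.

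For real $v$, the group $H^3(U_v,\mu)$ equals the equivariant cohomology of the real locus, because $3>\dim_{\mathbb R}U(\mathbb C)$. The components are contractible, so this is a sum of copies of $H^3(\mathbb R,\mu)=0$. ∎

## 4. Two lemmas in higher dimension

**Lemma 7.** Let $h:V\to Y$ be a smooth surjective morphism of varieties with geometrically integral fibres. Assume that $Y$ is affine, has positive dimension and satisfies (SA). Assume that each real component of $V$ maps onto a real component of $Y$. Fix a datum on $V$ and $a\in\Sigma^{\rm Br}$.

Then there are a closed point $y\in Y$ and admissible points $x_w\in V_y(k(y)_w)$, for all places $w$ of $k(y)$, with $\sum_w\psi(x_w)=a$. We may impose (i) and (ii) on $y$, and (iii) for points whose fibre has an admissible rational point.

*Proof.* Let $\Omega'_v$ be the set of closed points $t$ of $Y_v$ such that $V_t$ has a $k_v(t)$-point in $\Omega_v$. Let $A_0\subset A$ be generated by the differences of the values of two such lifts of one point. Let $\psi'_v(t)\in A/A_0$ be the value of any lift. This is a datum, by the existence of local sections and, at almost all places, by Lang–Weil and Hensel's lemma.

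If $b$ induces $\lambda\psi'$, then $h^*b$ induces $\lambda\psi$. This is clear at points having the same residue field as their image, and follows at the others by perturbation. So $a\bmod A_0$ lies in $\Sigma^{\rm Br}(Y)=\Sigma(Y)$.

Corollary 4 gives an admissible $y$ with this value. By (iii), we can arrange that each of our generators of $A_0$ occurs as a difference of lifts at $|A|$ localisations of $y$, all these localisations being distinct. Switching lifts at them corrects the total value by any element of $A_0$. ∎

**Lemma 8 (cancellation).** Fix a datum on an affine variety $Y$ of dimension $r+1\ge2$, with $T$ containing the places dividing $|A|$. Let $c_j$ be finitely many distinct non-integral closed points of $Y_{v_j}$, with $v_j\notin T$. The following holds whenever the points $c'_j\neq c_j$ are sufficiently close to the $c_j$.

If $z$ is a global cycle such that $z-\sum_{v_j=v}(c_j-c'_j)$ is admissible at every place $v$, then $\sum_{v\in T}\psi_v(z)\in\Sigma$.

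The required closeness does not depend on $z$.

*Proof.* Fix one of the places $v=v_j$ and put $F_j=k_v(c_j)$. Choose generators $h_i$ of the ideal of $\{c_j:v_j=v\}$ in $k_v[Y]$ that define a finite map to affine space. For small $\varepsilon\in|k_v^*|$, the affinoid $B=\{|h_i|\le\varepsilon\}$ is a disjoint union of closed polydiscs $B_j$ over $F_j$, centred at the $c_j$. It contains no integral point, and $k_v[Y]$ is dense in $\mathcal O(B)$. We require $c'_j\in B_j(F_j)$.

Choose coordinates $u_0,\dots,u_r$ identifying each $B_j$ with the unit polydisc, with $c_j$ and $c'_j$ on the $u_0$-axis. Let $Z$ be the union of $\mathrm{supp}\,z$ and an admissible closed point, which exists by Corollary 4. Then $Z$ meets $B_j$ exactly in $c_j$ and $c'_j$. So $u_1,\dots,u_r$ lie in $I_Z\mathcal O(B)$, in which $I_Z\otimes k_v$ is dense.

By weak approximation, choose general $g_1,\dots,g_r\in I_Z$ of large degree with $|g_i-u_i|<1$ on every $B_j$, at all the places concerned. They cut out a smooth geometrically integral affine curve $U\supset Z$. Since $u_0,g_1,\dots,g_r$ are again coordinates on $B_j$, the intersection $U\cap B_j$ is a closed disc over $F_j$ containing $c_j$ and $c'_j$.

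Let $J$ be the generalised Jacobian of $U$ and $p$ the residue characteristic of $v$. Map the disc to $J$ by $c\mapsto c-c_j$. For $l$ prime to $p$, the pull-back of $[l]:J\to J$ is geometrically trivial, by Kummer theory on a disc. It is trivial at $c_j$, hence trivial. So $c_j-c'_j$ is divisible in $J(F_j)$ by every such $l$, and the same holds for its norm to $J(k_v)$.

The quotient of $J(k_v)$ by the open subgroup of admissible classes is finitely generated. The image of $c_j-c'_j$ in it is therefore killed by a power of $p$.

Thus, for some $q$ prime to $|A|$, the cycle $qz$ is equivalent on $U$ to an admissible cycle at each $v_j$. Since $\psi_{v_j}=0$, Lemma 3 gives $q\sum_{v\in T}\psi_v(z)\in\Sigma$. Multiplication by $q$ is invertible on $A/\Sigma$, which proves the lemma. ∎

## 5. Strong approximation on finite gerbes

Let $\Pi\subset SL_N(\mathbb Z)$ be a finite group, with $N\ge2$, and let $\Delta$ be a normal subgroup. For a $\Pi/\Delta$-torsor $B'\to B$, put
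$$Y=\Pi\backslash(B'\times SL_N)\longrightarrow B .$$
This morphism is affine and étale locally trivial with fibre $\Delta\backslash SL_N$. The group $SL_N$ acts on $Y$ on the right.

**Theorem 9.** The variety $Y$ satisfies (SA) in the following two cases:

- **(P)** $B=\mathrm{Spec}\,k$ and $Y$ has points everywhere locally;
- **(Q)** $B=U$ is an affine curve whose completion has a Jacobian with finite Ш.

We argue by induction on $|\Delta|$, over all number fields. In case (Q), the map $Y\to U$ is locally trivial on real points. So Lemma 7 applies to it, by Proposition 5.

### Case (Q) with $\Delta=1$

Given $a\in\Sigma^{\rm Br}$, Lemma 7 yields an admissible adelic point of value $a$ on a fibre $Y_\theta\cong SL_N$. This group satisfies strong approximation off the archimedean places, and $SL_N(\mathbb R)$ is connected. So $Y_\theta$ has an admissible rational point of value $a$.

### Case (P), from (Q) for trivial or smaller groups

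Take a datum with values in $p^{-i}\mathbb Z/\mathbb Z$ and $\Sigma=0$. Let $\Pi_p$ be a Sylow $p$-subgroup of $\Pi$ and put $\Delta_p=\Delta\cap\Pi_p$. Over some field $k_1\supset k(\mu_p)$ of degree prime to $p$, the torsor $B'$ reduces to a $\Pi_p/\Delta_p$-torsor $B_1$. The map
$$\rho:Y_1=\Pi_p\backslash(B_1\times SL_N)\to Y$$
is finite étale of degree prime to $p$. If $b$ induces $\psi\rho_*$, its corestriction induces $(\deg\rho)\psi$. So it suffices to prove (SA) for $Y_1$.

If $\Delta_p=1$, apply (Q) to $Y_1\times\mathbb A^1\to\mathbb A^1$, and then Lemma 2.

Otherwise choose $\Delta'\subset\Delta_p$ of index $p$ and normal in $\Pi_p$. Identify the central subgroup $\Delta_p/\Delta'$ of $\Pi_p/\Delta'$ with $\mu_p$. The obstruction to lifting $B_1$ to a $\Pi_p/\Delta'$-torsor lies in $\mathrm{Br}(k_1)[p]$, and it vanishes on $Y_1$. Pulling back local points of $Y$ gives local zero-cycles of degree prime to $p$ on $Y_1$ at every place. So the obstruction is zero, and there is a lift $B_2$.

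The contracted product $U'=B_2\times^{\mu_p}\mathbb G_m$ is a $\Pi_p/\Delta'$-torsor over $\mathbb G_m/\mu_p\cong\mathbb G_m$. By (Q) for $\Delta'$, the variety $\Pi_p\backslash(U'\times SL_N)$ satisfies (SA). It is a $\mathbb G_m$-torsor over $Y_1$, hence dense open in a line bundle over $Y_1$. Lemma 2 gives (SA) for $Y_1$.

### Case (Q), from (P) for the same $\Delta$

By Lemma 2 we may shrink $U$, so that $H^3(U,\mu)=0$ by Lemma 6. Fix a datum and $a\in\Sigma^{\rm Br}$, and put $n=|A|\,|\Delta|$. We shall find a point of value $a$ that is non-integral at a few auxiliary places, and then cancel its non-integral localisations.

**Step 1: an auxiliary cover.** Lift an admissible closed point of $Y$ to $(t_0,g_0)\in(B'\times SL_N)(k')$, where $k'$ is a totally imaginary number field containing $k(\mu_n)$. Let $U_1$ be the component of $B'_{k'}$ containing $t_0$, and let $J_1$ be its generalised Jacobian. Enlarge $T$ so that $n$ is invertible and all these objects have good reduction outside $T$.

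Choose a ray class field $k''/k'$ such that every prime $\mathfrak p$ outside $T$ that splits in $k''$ has a generator $\pi_{\mathfrak p}$ which is an $n$-th power at all places above $T$. Put
$$U''=\{(t,\xi)\in U_1\times J_1:\ t-t_0=n\xi\}\otimes_{k'}k''.$$
It is finite étale over $U$.

For each cyclic subgroup $I\subset\Delta$, of order $r$, fix an isomorphism $I\cong\mu_r$ over $k'$ and put $Q_I=I\backslash SL_N$. For a field $F\supset k'$, the orbits of $SL_N(F)$ on $Q_I(F)$ correspond bijectively to $F^*/F^{*r}$. We call this class the *invariant* of a point. There is a natural $U$-morphism
$$Z=\coprod_I U''\times Q_I\longrightarrow Y.$$

**Step 2: a finite group of Brauer classes.** *There are a finite subgroup $\mathcal B\subset\mathrm{Br}\,Y$ and a Hilbert subset $H_0\subset U$ with the following property. If $\theta\in H_0$, $b\in\mathrm{Br}\,Y_\theta$, and $b|_{Z_\theta}$ is constant on each component, then $b\in\mathcal B|_{Y_\theta}+\mathrm{Br}\,k(\theta)$.*

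Let $\mathcal K_Y$ and $\mathcal K_Z$ be the truncations to degrees $[1,2]$ of the derived direct images of $\mu$ on $U$. Both families are étale locally constant, and $H^1$ and $H^2$ of $SL_{N,\bar k}$ with coefficients in $\mu$ vanish. So these complexes commute with base change and have finite locally constant cohomology, given by the cohomology of $\Delta$ and of the groups $I$.

The map $\mathcal H^1(\mathcal K_Y)\to\mathcal H^1(\mathcal K_Z)$ is injective, because a character of $\Delta$ is determined on cyclic subgroups. So $\mathcal F=\mathrm{Cone}(\mathcal K_Y\to\mathcal K_Z)[-1]$ has no cohomology below degree 2. Hence $H^2(U,\mathcal F)=H^0(U,\mathcal H^2\mathcal F)$ is finite, and it equals $H^2(\theta,\mathcal F)$ for $\theta$ in a Hilbert subset $H_0$.

Since $H^3(U,\mu)=0$, the image of this group in $H^2(U,\mathcal K_Y)$ lifts to $H^2(Y,\mu)$. Let $\mathcal B$ be generated by the images of such lifts in $\mathrm{Br}\,Y$.

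The Picard groups of $Y_\theta$ and $Z_\theta$ are finite, so their Brauer groups equal $H^2(-,\mu)$. For $b$ as in the statement, the image of $b$ in $H^2(\theta,\mathcal K_Y)$ comes from $H^2(\theta,\mathcal F)$. So $b$ differs from an element of $\mathcal B$ by a constant.

**Step 3: choosing a fibre.** Adjoin evaluation on $\mathcal B$ to $\psi$. Then $(a,0)$ lies in $\Sigma^{\rm Br}$ for the new datum. Lemma 7 gives $\theta\in H_0$ and an admissible adelic point $x$ of $Y_\theta$, orthogonal to $\mathcal B$, with $\psi(x)=a$. Put $L=k(\theta)$. The point $\theta$ is integral outside $T$.

Consider a point $u\in U''_\theta(k_v)$ with $v\notin T$. It determines:

- a place $w$ of $L$ with $L_w=k_v$;
- a prime $\mathfrak p$ of $k'$ that splits in $k''$, with $k'_{\mathfrak p}=k_v$;
- an integral point $t_u\in U_1(k'_{\mathfrak p})$.

The class $t_u-t_0$ is $n$ times an integral class, since $[n]$ is finite on the model of $J_1$. For each $I$ choose $q\in Q_I(k_v)$ with invariant $\pi_{\mathfrak p}$, and let $c_{u,I}=[t_u,q]\in Y_\theta(L_w)$.

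Let $\mathcal N$ be the group of Lemma 1 for $Y_\theta$, $T$ and $n$. *If $b\in\mathcal N$ vanishes at every $c_{u,I}$, then $b\in\mathcal B|_{Y_\theta}+\mathrm{Br}\,L$.*

To see this, let $L''$ be a residue field of $U''_\theta$. Since $H^2(I,\mathbb Q/\mathbb Z)=0$, the restriction of $b$ to $Q_{I,L''}$ is $b_0+\chi\cup\tau$. Here $b_0$ is constant, $\chi\in H^1(L'',\mathbb Z/r)$, and $\tau$ is the class of the torsor $SL_N\to Q_I$. At a place $u$ of $L''$ of degree one over $k$ and outside $T$, the class $b$ vanishes at $[t_u,1]$ and at $c_{u,I}$. Hence $(\chi,\pi_{\mathfrak p})_u=0$. So $\chi$ splits at almost all such places, and $\chi=0$ by Chebotarev's theorem. Step 2 now applies.

By Lemma 1, vanishing at finitely many of the $c_{u,I}$ already forces this conclusion. Restrict the original datum to $Y_\theta$. For each of these finitely many points, enlarge $\Omega_w$ by all closed points $c$ lying in $c_{u,I}\cdot SL_N(L_w(c))$, keeping $\psi_w=0$. This is still a datum, as the orbit map is smooth.

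If an $n$-primary class $b$ induces $\lambda\psi$ on the enlarged datum, then $b\in\mathcal B|_{Y_\theta}+\mathrm{Br}\,L$. Thus $\lambda(a)=\sum_w\mathrm{inv}\,b(x_w)=0$. By (P) and Corollary 4, some closed point $y\in Y_\theta$ is admissible for the enlarged datum and has value $a$.

As a cycle on $Y$, the point $y$ is admissible except for finitely many non-integral localisations $c_j$ at places outside $T$. Each $c_j$ lies in the orbit of some $c_{u,I}$.

**Step 4: partners.** *For each $j$ there is a global cycle $y_j$ on $Y$, admissible except for one localisation $c'_j\ne c_j$ of multiplicity one that is arbitrarily close to $c_j$, and with $\sum_{v\in T}\psi_v(y_j)\in\Sigma$.*

Put $F=k_v(c_j)$ and $\pi=\pi_{\mathfrak p}$. Write $c_j=[t_u,q_0]$, where $q_0\in Q_I(F)$ has invariant $\pi$. Pull the datum back along $\iota:U_1\to Y$, $t\mapsto[t,g_0]$. At $\mathfrak p$, keep only those integral points whose residue field contains an $n$-th root of $\pi$.

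The admissible classes at $\mathfrak p$ form an open, hence closed, subgroup. It contains $n$ times every integral class: base change an integral point to $k_v(\pi^{1/n})$, perturb, and push forward.

Choose a closed point $e$ with residue field $F$, close to the cycle $[F:k_v]\,t_u$. Then $[F:k_v]\,t_0-e$ has admissible class at $\mathfrak p$, and $t_0$ is admissible at every other place.

Lemma 3 gives a closed point $t\in U_1$, with residue field $K$, such that $\iota_*t$ is admissible on $Y$. One place $w_0\mid\mathfrak p$ has $K_{w_0}\cong F$, with $t$ near $t_u$. At all other places above $\mathfrak p$, the element $\pi$ is an $n$-th power.

Take $q\in Q_I(K)$ with invariant $\pi$. Its local orbit contains $q_0$ at $w_0$, and contains $Ig_0$ at the places above $T$. At every other place it contains integral points, because $\pi$ is a unit times an $n$-th power there. By strong approximation for $SL_N$, we may take $q$ near $q_0$ at $w_0$, near $Ig_0$ at the finite places above $T$, and integral elsewhere.

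Let $y_j$ be the push-forward of the $K$-point $[t,q]$. Since $K$ is totally imaginary, the archimedean places impose nothing. The value of $y_j$ at $T$ is $\psi(\iota_*t)\in\Sigma$, as required.

**Step 5: conclusion.** Lemma 8 applies to $y-\sum y_j$. Together with Step 4 it gives $a\in\Sigma$. ∎

## 6. Proof of Theorem A

### Part 1

We prove slightly more. Suppose given finitely many closed points $t_i\in C_{v_i}$, at finite places, whose fibres are smooth and have a rational point. Then $\theta$ can be chosen with a localisation arbitrarily close to each $t_i$.

Regard $\psi$ as a datum on $X$ for which every point is admissible. Orthogonality of $z$ gives $\psi(z)\in\Sigma^{\rm Br}$.

Choose a connected Galois étale cover $V_1$ of a dense open subset of $X$ such that
$$H^2(X_{\bar\eta},\mu_n)\to H^2(V_{1,\bar\eta},\mu_n)\quad\text{is zero.}$$
Then choose a connected Galois étale cover $V'\to V$ of a smaller open set, with group $\Pi$ and factoring through $V_1$, such that
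$$H^1(V_{1,\bar\eta},\mu_n)\to H^1(V'_{\bar\eta},\mu_n)\quad\text{is zero.}$$
These covers exist because the source groups are finite and die over $\overline{k(X)}$.

Embed $\Pi$ in some $SL_N(\mathbb Z)$ and put $\tilde V=\Pi\backslash(V'\times SL_N)$. This is an $SL_N$-torsor over $V$. Shrinking $V$, we may assume $\tilde V\cong V\times SL_N$.

Now restrict everything to a small affine open set $U\subset C$, and let $U'$ be the normalisation of $U$ in $k(V')$. We may assume the following.

- The map $U'\to U$ is a torsor under a quotient $\Pi/\Delta$.
- The map $V'\to U'$ is smooth and surjective with geometrically integral fibres.
- It has a $\Pi$-equivariant smooth compactification with relative normal crossings boundary, by equivariant resolution.
- The two vanishing statements hold over every geometric point of $U$, by generic base change.

Put $Y=\Pi\backslash(U'\times SL_N)$. It satisfies (SA) by Theorem 9. The map $\tilde V\to Y$ is smooth and surjective with geometrically integral fibres. It is locally trivial on real points by Ehresmann's theorem.

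Apply Lemma 2 to $\tilde V\subset X\times SL_N$, with the $v_i$ included in $T$. It gives $\psi(z)\in\Sigma^{\rm Br}(\tilde V)$. Lemma 7 then yields a closed point $y\in Y$ over some $\theta\in H$, with $k(y)=k(\theta)$, and an adelic point of $W=\tilde V_y$ of value $\psi(z)$. The conditions at the $t_i$ follow from (iii), after moving the given rational points into $V$.

The map $W\to X_\theta$ factors through the fibre $W_1$ at $y$ of $\Pi\backslash(V_1\times_UU'\times SL_N)$. Geometrically, $W\to W_1$ is the map from a component of $V'_{\bar\theta}$ to $V_{1,\bar\theta}$.

By the first vanishing, any class in $H^2(X_\theta,\mu_n)$ becomes geometrically trivial on $W_1$. By the second, its Hochschild–Serre component in $H^1(k(\theta),H^1(W_{1,\bar k},\mu_n))$ dies on $W$. Since $W$ is geometrically connected, the class is constant on $W$. The image in $X_\theta$ of our adelic point is therefore orthogonal to $\mathrm{Br}(X_\theta)[n]$. ∎

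**Remark.** For $n=1$ we can apply Lemma 7 directly to $f^{-1}(U)\to U$. The proofs of Lemmas 2 and 7 then use only orthogonality to $\mathrm{Br}\,X\cap f^*\mathrm{Br}\,k(C)$. If all fibres are geometrically integral, this group is $f^*\mathrm{Br}\,C$. Taking for $\psi$ the degree or the cycle class modulo an integer recovers the main theorem of [L].

### Part 2

Shrink $U$ so that $H^3(U,\mu)=0$ and $X_U\to U$ is smooth, with a finite étale multisection of degree $d$. Put $m=2d|A|$ and let $\mu'$ be the $m$-primary part of $\mu$. Since $H^1(X_\eta,\mathcal O)=0$, some integer $e$ kills $R^1f_*\mu'$.

**Brauer groups of the fibres.** The group $R=H^0(U,R^2f_*\mu')$ is of cofinite type. For each $p\mid m$, the monodromy group on the $p$-part is a compact $p$-adic Lie group, so its Frattini subgroup is open [Se, §10.6]. After shrinking $H$, we therefore have $H^0(\theta,R^2f_*\mu')=R$ for all $\theta\in H$.

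Let $\tilde H$ be the kernel of the trace $H^2(X_U,\mu')\to H^2(U,\mu')$ along the multisection. By the Leray spectral sequence, the kernel and cokernel of $\tilde H\to R$ are killed by $de$. So $de\tilde H$ is of cofinite type, and its maximal divisible subgroup $D$ maps onto $R_{\rm div}$.

Let $e'$ kill $R/R_{\rm div}$. Modulo $D$, any class in $H^2(X_\theta,\mu')$ has a representative that becomes constant after multiplication by $ee'$. Since $2\,\mathrm{Br}\,k(\theta)$ is divisible, the integer $n_0=2ee'$ satisfies
$$\mathrm{Br}(X_\theta)[m^\infty]\subset D|_{X_\theta}+\mathrm{Br}(X_\theta)[n_0]+\mathrm{Br}\,k(\theta)\qquad(\theta\in H).\tag{$*$}$$

**The divisible part.** The dual $D^*$ is a finitely generated torsion-free module over $\prod_{p\mid m}\mathbb Z_p$. Let $t$ be a closed point of $U_v$, with $v$ finite and $X_t(k_v(t))\neq\emptyset$. Let $\Lambda_t\subset D^*$ be the image of the degree-zero cycles of $X_t$. Each such cycle lies on a smooth projective curve, whose $\mathrm{Pic}^0$ is profinite. So $\Lambda_t$ is a submodule.

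The sum $\Lambda$ of all the $\Lambda_t$ is generated by cycles on finitely many fibres $X_{t_i}$. These cycles deform to nearby fibres. By Nakayama's lemma, $\Lambda=\sum\Lambda_{t'_i}$ whenever the $t'_i$ are close to the $t_i$.

Let $e''$ kill the torsion of $D^*/\Lambda$. Apply Part 1 with $n=e''n_0m$ and these $t_i$, obtaining $\theta$ and $x$. Let $\epsilon\in D^*$ be given by pairing with $x$. It kills $D[n]$, so $\epsilon\in nD^*$.

Let $y$ be the global cycle of degree $d$ cut out on $X_\theta$ by the multisection. Then $d\epsilon$ is given by pairing with the degree-zero cycles $dx_w-y$. Archimedean places contribute nothing, as $D^*$ is torsion-free. Since $\Lambda$ is closed, $d\epsilon\in\Lambda$.

Hence $\epsilon/n$ is torsion modulo $\Lambda$, and $\epsilon\in n_0m\Lambda$. Subtract from $x$ the corresponding $n_0m$-fold multiples of local degree-zero cycles. This preserves $\psi(x)$. By $(*)$, the family $x$ is now orthogonal to $\mathrm{Br}(X_\theta)[m^\infty]$.

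**The other primes.** For each finite $w$, place $dx_w-y$ in the profinite group $\mathrm{Pic}^0$ of a curve. Write it as $u_w+du'_w$, with $u_w$ in the pro-$m$ part and $u'_w$ in the complementary part. Replace $x_w$ by $x_w-u'_w$.

Since $u'_w$ is divisible by every power of $m$, this changes neither $\psi(x)$ nor the pairing with $m$-primary classes. If $b$ has order prime to $m$, we now have $d\,b(x_w)=b(y)$ at every place. So $x$ is orthogonal to $b$ by reciprocity. ∎

## 7. Proofs of Theorem B and Corollary C

**Parts 1 and 3 of Theorem B.** We use Theorem A(2) for part 1 and Theorem A(1) for part 3.

For (E₁), let $m$ be the degree of a closed point of $X$, and let $\psi$ be the degree modulo $m$ at one finite place. We obtain $\theta$ with $[k(\theta):k]\equiv1\pmod m$ such that $X_\theta$ has a zero-cycle of degree 1 over $k(\theta)$. So $X$ has a zero-cycle of degree 1.

For (E′), first fix $m$ and a finite set $S$. Let $\psi$ be a character of $\prod_{v\in S}CH_v(X)/m$ that kills all global cycles. Theorem A and the hypothesis on the fibres give a global cycle of value $\psi(z)$, so $\psi(z)=0$. Hence $z$ agrees modulo $m$ at $S$ with a global cycle $z_S$.

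Now let $\mathcal X$ be a smooth projective model over $\mathcal O_T$, with $m$ invertible, and let $\delta=\dim X$. Saito and Sato [SS, Thm 1.16] prove that for $v\notin T$ the cycle map
$$CH_1(\mathcal X_{\mathcal O_v})/m\to H^{2\delta}(\mathcal X_{\mathcal O_v},\mathbb Z/m(\delta))$$
is bijective. Taking closures of cycles, the map $Z_0(X)\to\prod_{v\notin T}CH_0(X_v)/m$ thus factors through the finite group $H^{2\delta}(\mathcal X,\mathbb Z/m(\delta))$.

Let $S\supset T$ run through an exhausting sequence. Infinitely many $z_S$ have the same image outside $T$, and any of them agrees with $z$ modulo $m$ everywhere.

**Part 2.** The hypothesis implies $H^1(X_\eta,\mathcal O)=0$, so (E′) holds for $X$. Give $\widehat{CH}_{\mathbf A}(X)$ the product of the inverse limit topologies. It remains to show that the image of $\varprojlim CH_0(X)/m$ is closed.

Decomposition of the diagonal of $X_\eta$ gives an integer $e>0$ and a multisection cycle $\sigma$ such that $e\alpha=\sigma\cdot f^*f_*\alpha$ for all $\alpha\in CH_0(X_F)$ and all fields $F\supset k$. So $e$ kills $\ker f_*$. By Mordell–Weil, $CH_0(X)=\mathcal T\oplus\mathbb Z^r$, with $\mathcal T$ killed by some integer $m$. The completion is $\mathcal T\oplus\hat{\mathbb Z}^r$.

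Take $T$ as above. The image of $\mathcal T$ outside $T$ is finite, since it is torsion in a quotient of the finitely generated module $\varprojlim_iH^{2\delta}(\mathcal X,\mathbb Z/m^i(\delta))$. For finite $v\in T$, the torsion of $CH_0(X_v)$ has finite exponent $e_v$, so it injects into $CH_0(X_v)/e_v$. The archimedean factors are finite.

So the image of $\mathcal T$ is discrete, hence closed. Its sum with the compact image of $\hat{\mathbb Z}^r$ is closed. ∎

**Corollary C.** The fibres of $(X'\times\mathbb G_m)/\mu_r\to\mathbb G_m/\mu_r$ are twists of $X'$. By Hilbert's Theorem 90, the total space is birational to $(X'/\mu_r)\times\mathbb P^1$. Compactify it over $\mathbb P^1$ and apply Theorem B(1). The conclusion follows because (E₁), (E′) and (E) are stable birational invariants of smooth projective varieties. When the action is free, the fibres over $0$ and $\infty$ have multiplicity $r$, so allowing multiple fibres is essential here.

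An Enriques surface $X$ is the quotient of a K3 surface by $\mu_2$, and it has $CH_0=\mathbb Z$ over algebraically closed fields (Bloch–Kas–Lieberman). If (E′) holds for $X$ over all finite extensions of $k$, then Theorem B(2) for $X\times\mathbb P^1\to\mathbb P^1$ gives (E). ∎
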